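\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\WT}[1]{\widetilde{#1}}
\newcommand{\WH}[1]{\widehat{#1}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Kaledin's conjecture\\for complex analytic symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Xu and Zhuang proved Kaledin's conjecture that the singularities of algebraic symplectic varieties are conical. We prove it for all complex analytic symplectic singularities: every such germ is holomorphically symplectomorphic to the germ of a conical symplectic variety at its vertex. The main step is to show that the germ is algebraic, which fails for canonical singularities in general. We also obtain conical normal forms near the fibres of projective contractions of holomorphic symplectic manifolds, and for contact singularities.
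\end{abstract}
\maketitle

\section{Introduction}
Symplectic singularities were introduced by Beauville \cite{Be}. They arise from contractions of holomorphic symplectic manifolds, from moduli of sheaves, and from Hamiltonian reduction. The basic examples, such as symplectic quotient singularities and normalized nilpotent orbit closures, are \emph{conical}: they are affine varieties with a contracting $\CC^*$-action which rescales the symplectic form. Kaledin \cite{Ka1}, \cite{Ka2} conjectured that cones are the only local models. Namikawa and Odaka \cite{NO} proved this for singularities of smoothable projective symplectic varieties. Xu and Zhuang then proved it for all algebraic varieties, by means of local K-stability.

\begin{theorem}[\cite{XZ} Theorem 1.2]\label{thm:XZ}
Let $V$ be a complex algebraic variety with klt singularities, whose regular locus carries an algebraic closed non-degenerate two form. Then the completion of $V$ at any closed point is isomorphic to the completion of a conical symplectic variety at its vertex.
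\end{theorem}

They also show that the cone is unique (\cite{XZ} section 6), and they use a Darboux theorem, proved in an appendix, to pass from formal to analytic isomorphisms. Odaka \cite{Od} proved that the cone carries a hyperk\"ahler cone metric.

These results start from an algebraic variety. But the definition of a symplectic singularity is a local analytic one, and analytic germs are the natural setting of the classification problem (see \cite{Na1}). The difference is a real one. By Whitney \cite{Wh}, a non-isolated analytic singularity need not be algebraic, and this happens even for canonical hypersurface singularities (Remark \ref{rmk:whitney}). Algebraicity is known for isolated singularities, by Artin (\cite{Ar} Theorem 3.8). It is also known for the singularities of primitive symplectic compact K\"ahler varieties, since these have locally trivial deformations to projective varieties by Bakker and Lehn \cite{BL}. Neither argument applies to a general germ.

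In this paper, we prove the conjecture with no algebraicity, compactness or K\"ahler assumption, and with no restriction on the singular locus.

\begin{theorem}\label{thm}
Let $(X,\omega)$ be a complex analytic space with symplectic singularities, and let $x\in X$. Then there exist a conical symplectic variety $(C,\omega_C)$ with vertex $0$ and a biholomorphism of germs
$$\varphi:(X,x)\longrightarrow (C,0)\qquad\textrm{with}\qquad \varphi^*\omega_C=\omega .$$
In particular, every complex analytic symplectic singularity is algebraic, together with its symplectic form.
\end{theorem}

We do not give a new proof of Theorem \ref{thm:XZ}, which is an input here. What is new is the algebraicity of $(X,x)$, and we prove it by induction on the dimension. In section \ref{sec:zeros}, we show that away from a discrete set $X$ is locally the product of $\CC^2$ with a smaller symplectic singularity. So we may assume that $X$ is algebraic at all points near $x$ other than $x$. The difficulty is that these local models are unrelated to each other, and that the equations of a non-isolated singularity are not determined by a finite jet. In section \ref{sec:kahler}, we convert the existence of the local models into finitely many identities among K\"ahler differentials at $x$. In section \ref{sec:model}, we deform $X$ to an algebraic germ while keeping these identities, and use them to trivialize the deformation by Moser's method \cite{Mo}.

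Section \ref{sec:app} contains consequences. There are only countably many germs of analytic symplectic singularities. Also, a neighbourhood of any fibre of a projective contraction of a holomorphic symplectic manifold is modelled on a conical symplectic resolution, and there is a normal form for contact singularities.

\section{Symplectic singularities and differential forms}
The material in this section is known. We include the proofs which are needed to use it for holomorphic forms on analytic germs.

\subsection{Reflexive forms and vector fields}
Let $X$ be a normal complex space. A \emph{reflexive $k$-form} on $X$ is a holomorphic $k$-form on $X_\reg$. Such forms are the sections of the coherent sheaf $\Omega^{[k]}_X=(\Omega_X^k)^{**}$. By normality, a holomorphic vector field $v$ on $X_\reg$ is the same as a derivation of $\CO_X$, and we call it a vector field on $X$. Its value $v(x)$ is the Zariski tangent vector $g\mapsto v(g)(x)$.

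A vector field has a local holomorphic flow, which preserves every coherent ideal preserved by the field. We will use the flow box theorem (see \cite{Fi} Chapter 2): if $v(x)\neq0$, there is a function $g$ with $g(x)=0$ and $v(g)=1$, and for any such $g$ the flow gives an isomorphism
\begin{equation}\label{flowbox}
(X,x)\cong(\{g=0\},x)\times(\CC,0),
\end{equation}
under which $g$ is the second projection and $v=\partial/\partial g$.

\subsection{Symplectic singularities}
\begin{definition}\label{def:symp}
A complex space with \emph{symplectic singularities} is a normal complex space $X$ with rational singularities, together with a closed reflexive two form $\omega$ which is non-degenerate at every point of $X_\reg$.

It is a \emph{conical symplectic variety} if $X=\Spec\bigoplus_{i\geq0}R_i$ is a graded affine variety with $R_0=\CC$, and $\omega$ is algebraic and homogeneous of positive weight.
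\end{definition}
Instead of rationality, Beauville asks that $\omega$ extend holomorphically to a resolution. The two conditions are equivalent, also for analytic spaces (see \cite{Be} Proposition 1.3, \cite{KS} and \cite{BL} section 3).

For a holomorphic function $f$, we define the vector field $H_f$ by $i_{H_f}\omega=df$, and set $\{f,g\}=H_f(g)$. This bracket is skew-symmetric, and $[H_f,H_g]=H_{\{f,g\}}$.

\subsection{Restriction of reflexive forms}
We use the following theorem of Kebekus and Schnell.
\begin{theorem}[\cite{KS} section 14]\label{thm:pull}
To each holomorphic map $h:X'\to X$ of complex spaces with rational singularities, one can associate a linear map $h^*$ from reflexive $k$-forms on $X$ to reflexive $k$-forms on $X'$. These maps are compatible with composition, and agree with the usual pull-back on $X'_\reg\cap h^{-1}(X_\reg)$.
\end{theorem}
In particular, a reflexive form $\beta$ extends to any resolution. It also has a restriction $\beta|_Z$ to any locally closed submanifold $Z\subset X$, even one inside the singular locus. Functions are restricted in the usual way. Compatibility with the composition $Z\to X\to\CC$ gives $(df)|_Z=d(f|_Z)$.

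\begin{lemma}\label{lem:contract}
Let $X$ have rational singularities, let $Z\subset X$ be a locally closed submanifold, and let $v$ be a vector field on $X$ which vanishes at every point of $Z$. Then $(i_v\beta)|_Z=0$ for every reflexive form $\beta$ of positive degree.
\end{lemma}
\begin{proof}
The statement is local, so we may assume that $Z$ is closed and connected. We may also assume that it is nowhere dense, since otherwise $v=0$ near $Z$. Let $\pi:Y\to X$ be the functorial resolution of $X$ followed by the functorial principalization of the ideal of $Z$ (see \cite{Wl}). Then $\pi^{-1}(Z)$ is a divisor with simple normal crossings. Choose a component $E$ for which the induced map $g:E\to Z$ is surjective.

The flow of $v$ fixes $Z$ pointwise. By functoriality it lifts to $Y$, and $v$ lifts to a vector field $\WT v$ (cf. \cite{GKK} section 4). The lifted flow preserves $E$ and each fibre of $g$. Hence $\WT v$ is tangent to $E$ and $dg(\WT v)=0$. By Theorem \ref{thm:pull},
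$$g^*\big((i_v\beta)|_Z\big)=(i_{\WT v}\,\pi^*\beta)|_E=i_{\WT v}\,g^*(\beta|_Z)=0 .$$
The lemma follows, as $g$ is a submersion at a general point.
\end{proof}

\subsection{Poincar\'e lemma and Darboux theorem}
The next lemma goes back to Campana and Flenner \cite{CF} for isolated singularities, and to Kaledin \cite{Ka1} for symplectic forms.
\begin{lemma}[Poincar\'e lemma]\label{lem:poincare}
On a germ $(X,x)$ with rational singularities, a closed reflexive form $\beta$ of degree $k=1$ or $2$ is the differential of a reflexive form.
\end{lemma}
\begin{proof}
We may assume $\dim X>0$. Take a resolution $\pi:Y\to X$ for which the reduced fibre $F=\pi^{-1}(x)$ is a divisor with simple normal crossings. By Theorem \ref{thm:pull}, the closed form $\pi^*\beta$ restricts to zero on each component of $F$. The complex $\Omega_F^\bullet/\textrm{torsion}$ is a resolution of $\CC_F$ (\cite{Fr} Proposition 1.5), so the class of $\pi^*\beta$ in $H^k(F,\CC)$ is zero. As $\pi$ is proper, its class in $H^k(Y,\CC)$ becomes zero after we replace $X$ by a small Stein neighbourhood of $x$. This settles the case $k=1$.

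For $k=2$, the class is, up to sign, the image of $\pi^*\beta$ under the connecting maps
$$H^0(Y,\Omega^{2}_{cl})\to H^1(Y,\Omega^{1}_{cl})\to H^2(Y,\CC)$$
of the sequences $0\to\Omega^1_{cl}\to\Omega^1\to\Omega^2_{cl}\to0$ and $0\to\CC\to\CO\to\Omega^1_{cl}\to0$. The second map is injective because $H^1(Y,\CO_Y)=0$. So the first map kills $\pi^*\beta$, which means that $\pi^*\beta$ is the differential of a holomorphic one form on $Y$. This form defines a one form on $X_\reg$ by Hartogs' theorem.
\end{proof}

The following uniqueness theorem is in the appendix of \cite{XZ} mentioned above. The homogeneous case is due to Namikawa \cite{Na1}.
\begin{theorem}[Darboux theorem]\label{darboux}
Let $\omega_0$ and $\omega_1$ be two symplectic forms on a germ $(X,x)$ with rational singularities. Then some automorphism $\varphi$ of $(X,x)$ satisfies $\varphi^*\omega_1=\omega_0$.
\end{theorem}
\begin{proof}
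Write $\omega_1-\omega_0=d\alpha$ by Lemma \ref{lem:poincare}. By Lemma \ref{lem:contract} with $Z=\{x\}$, the number $\alpha(w)(x)$ depends only on the value $w(x)$ of the vector field $w$. Subtracting the differential of a suitable function from $\alpha$, we may therefore assume that
\begin{equation}\label{eq:alpha}
\alpha(w)(x)=0\qquad\textrm{for every germ of a vector field } w .
\end{equation}
Let $\dim X=2n$, and put $\omega_t=\omega_0+t\,d\alpha$ for $t\in\CC$. We have $\omega_t^n=h_t\,\omega_0^n$, where $h_t$ is a polynomial in $t$ with coefficients in $\CO_{X,x}$. By normality $h_1$ is a unit. So the set $P=\{t\in\CC\mid h_t(x)\neq0\}$ contains $0$ and $1$, and it is connected because its complement is finite.

Near a point $(x,t_0)$ with $t_0\in P$, the equation $i_{v_t}\omega_t=-\alpha$ defines a vector field $v_t$ depending holomorphically on $t$. If $H^t_g$ is the Hamiltonian field of $g$ for $\omega_t$, then $v_t(g)=\omega_t(H^t_g,v_t)=\alpha(H^t_g)$. Hence $v_t(x)=0$ by \eqref{eq:alpha}. The flow of $\partial_t+v_t$ thus gives automorphisms $\varphi_t$ of $(X,x)$ for $t$ near $t_0$, and
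$$\frac{d}{dt}\varphi_t^*\omega_t=\varphi_t^*(d\alpha+d\,i_{v_t}\omega_t)=0.$$
So the equivalence class of $\omega_t$ is locally constant on $P$.
\end{proof}

\section{Xu-Zhuang's theorem and holomorphic forms}\label{sec:XZ}
We call an analytic germ \emph{algebraic} if it is isomorphic to the analytic germ of a scheme of finite type over $\CC$ at a closed point. Theorem \ref{thm:XZ} requires the symplectic form to be algebraic as well. Here we remove that requirement.

\begin{prop}\label{prop:reduce}
Theorem \ref{thm} holds if the germ $(X,x)$ is algebraic.
\end{prop}
\begin{proof}
Identify $(X,x)$ with the germ at $q$ of a scheme $V$ of finite type, and let $2n$ be its dimension. Normality and rationality can be checked on the analytic germ. So we may assume that $V$ is a normal affine variety with rational singularities.

Write $\omega=d\alpha$ by Lemma \ref{lem:poincare}. Double duals commute with the flat extension $\CO_{V,q}\to\CO_{X,x}$. Hence $\alpha=\sum a_i\beta_i$, with algebraic reflexive one forms $\beta_i$ and with $a_i\in\CO_{X,x}$. Let $\fm$ be the maximal ideal of $\CO_{X,x}$. Choose $a_i'\in\CO_{V,q}$ with $a_i'-a_i\in\fm^2$, and put
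$$\omega'=d\Big(\sum a_i'\beta_i\Big).$$
This form is algebraic and closed, and $\omega'-\omega\in\fm\,\Omega^{[2]}_{X,x}$. As $\omega^n$ generates $\Omega^{[2n]}_{X,x}$, so does $(\omega')^n$. By faithful flatness, $(\omega')^n$ generates the canonical sheaf of $V$ on a Zariski neighbourhood of $q$. On this neighbourhood $\omega'$ is non-degenerate at the regular points, and the singularities are rational Gorenstein, hence klt.

Theorem \ref{thm:XZ} gives a conical symplectic variety $(C,\omega_C)$ with $\WH\CO_{V,q}\cong\WH\CO_{C,0}$. By \cite{Ar} Corollary 2.6, $(V,q)$ and $(C,0)$ have a common \'etale neighbourhood. So there is a biholomorphism $\psi:(X,x)\to(C,0)$. Now apply Theorem \ref{darboux} to $\omega$ and $\psi^*\omega_C$.
\end{proof}

\section{Zeros of the Poisson bracket}\label{sec:zeros}
Let $(X,\omega)$ have symplectic singularities, and let $\Sigma\subset X$ be the set of points at which all Hamiltonian vector fields vanish. In a local embedding with coordinates $x_i$, it is defined by the equations $\{x_i,x_j\}=0$. Hence it is a closed analytic subset.

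The two lemmas below are the parts of Kaledin's stratification and product decomposition \cite{Ka1} which we need, in analytic form (cf. \cite{BL}, \cite{KaS}). The second is Weinstein's splitting argument \cite{We}.

\begin{lemma}\label{lem:discrete}
The set $\Sigma$ is discrete.
\end{lemma}
\begin{proof}
Otherwise $\Sigma$ contains a locally closed submanifold $Z$ of positive dimension. For any local holomorphic function $f$, the field $H_f$ vanishes along $Z$. Lemma \ref{lem:contract} gives
$$d(f|_Z)=(i_{H_f}\omega)|_Z=0 .$$
This is impossible for all the coordinate functions of a local embedding of $X$.
\end{proof}

\begin{lemma}\label{lem:split}
If $p\notin\Sigma$, then $(X,p)\cong(X',p)\times(\CC^2,0)$, where $X'$ has symplectic singularities.
\end{lemma}
\begin{proof}
Choose $f$ with $f(p)=0$ and $H_f(p)\neq0$. By the flow box theorem, there is $g$ with $g(p)=0$ and $H_f(g)=1$. Then
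$$[H_f,H_g]=0,\qquad H_f(f)=H_g(g)=0,\qquad H_g(f)=-1 .$$
Apply \eqref{flowbox} to $H_f$ on $X$, and then to $-H_g$ on $\{g=0\}$. We obtain the product decomposition, with $X'=\{f=g=0\}$. The space $X'$ is normal with rational singularities because $X'\times\CC^2$ is. At a regular point, its tangent space is the $\omega$-orthogonal complement of the symplectic plane spanned by $H_f$ and $H_g$. So $\omega$ restricts to a symplectic form on $X'_\reg$.
\end{proof}

\section{Relations among K\"ahler differentials}\label{sec:kahler}
For a $\CC$-algebra $A$, we write $\dd:A\to\Omega_A$ for the universal $\CC$-linear derivation, with no continuity or finiteness condition. Let $\CO_p$ be the ring of holomorphic germs at $p\in\CC^N$, and let $\partial_j=\partial/\partial x_j$. In $\Omega_{\CO_p}$, the formula $\dd f=\sum_j\partial_jf\,\dd x_j$ holds for polynomials, but not for general power series. For an algebraic germ, the following substitute holds in any coordinates.

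\begin{lemma}\label{lem:local}
Let $I\subset\CO_p$ be the ideal of a reduced algebraic germ $(X,p)\subset(\CC^N,p)$. Then there are $\zeta_1,\dots,\zeta_N\in\Omega_{\CO_p}$ such that
\begin{equation}\label{eq:star}
\dd f-\sum_j(\partial_jf)\,\zeta_j\in I\,\Omega_{\CO_p}\qquad\textrm{for all } f\in I .
\end{equation}
\end{lemma}
\begin{proof}
Say that an ideal is \emph{good} if such $\zeta_j$ exist. We make three observations.
\begin{enumerate}
\item The expression in \eqref{eq:star} is a derivation in $f$, so it suffices to test generators of $I$. Hence an ideal generated by polynomials is good, with $\zeta_j=\dd x_j$.
\item Goodness is preserved by holomorphic changes of coordinates, since the old partial derivatives are $\CO_p$-linear combinations of the new ones.
\item If the ideal of $X\times\{0\}\subset\CC^N\times\CC^M$ is good, then so is $I$. Indeed, regard $f\in I$ as a function independent of the new variables $y$, and apply the homomorphism $y\mapsto0$ to \eqref{eq:star}.
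\end{enumerate}
Now take $p=0$, and let $\varphi:(X,0)\to(V,0)\subset(\CC^M,0)$ be an isomorphism onto a germ whose ideal is generated by polynomials. Extend $\varphi$ and $\varphi^{-1}$ to holomorphic maps $\Phi$ and $\Psi$ of the ambient germs. The automorphism $(x,y)\mapsto(x,y+\Phi(x))$ carries $X\times\{0\}$ to the graph of $\varphi$. The automorphism $(x,y)\mapsto(x-\Psi(y),y)$ carries this graph to $\{0\}\times V$. The lemma follows from (1)--(3).
\end{proof}

We next combine these relations at different points. From now on, $\CO=\CO_0=\CC\{x_1,\dots,x_N\}$ and $\fm$ is its maximal ideal.

\begin{prop}\label{prop:relation}
Let $X$ be a reduced analytic subspace of a neighbourhood of $0\in\CC^N$. Let $f=(f_1,\dots,f_r)$ be a column of generators of its ideal sheaf, and let $J=(\partial_jf_i)$ be the Jacobian matrix. Assume that $(X,p)$ is algebraic for all $p\in X\setminus\{0\}$. Then there is $k\geq1$ such that for every monomial $\mu$ of degree $k$ we have an identity
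\begin{equation}\label{eq:relation}
\mu\,\dd f=J\zeta_\mu+\theta_\mu f\qquad\textrm{in }(\Omega_\CO)^r ,
\end{equation}
where $\zeta_\mu\in(\Omega_\CO)^N$ and $\theta_\mu$ is an $r\times r$ matrix with entries in $\Omega_\CO$.
\end{prop}
\begin{proof}
Let $K$ be a small closed polydisc centered at $0$, and let $A$ be the ring of germs of holomorphic functions along $K$. It is noetherian by Frisch \cite{Fri}. By Cartan's Theorem B, its maximal ideals are $\fm_p=(x_1-p_1,\dots,x_N-p_N)$ for $p\in K$. The local homomorphism $A_{\fm_p}\to\CO_p$ induces an isomorphism of completions. Hence it is faithfully flat, and $A_{\fm_p}$ is regular of dimension $N$.

The derivations $\partial_j$ show that $A$ is excellent, by the Jacobian criterion (\cite{Ma1} Theorem 102). Thus $A_{\fm_p}\to\WH\CO_p$ is a regular homomorphism. As $\CO_p\to\WH\CO_p$ is faithfully flat, $A_{\fm_p}\to\CO_p$ is also regular (\cite{Ma2} Theorem 32.1).

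We now use Popescu's theorem \cite{Po}, \cite{Sw}: \emph{if $S\to S'$ is a regular homomorphism of noetherian rings, then $S'$ is a filtered colimit of smooth $S$-algebras.} For a smooth $A_{\fm_p}$-algebra $B$, the map $\Omega_A\otimes_AB\to\Omega_B$ is split injective. K\"ahler differentials commute with filtered colimits. So, for any $A$-module $T$, the second map in
\begin{equation}\label{eq:inj}
(T\otimes_A\Omega_A)_{\fm_p}\longrightarrow T\otimes_A\Omega_A\otimes_A\CO_p\longrightarrow T\otimes_A\Omega_{\CO_p}
\end{equation}
is injective. The first is injective by faithful flatness.

Take
$$T=A^r\big/\big(JA^N+(f_1,\dots,f_r)A^r\big),$$
and let $\kappa\in T\otimes_A\Omega_A$ be the class of the column $\dd f$. For $p\in K\setminus\{0\}$, the image of $\kappa$ in $T\otimes_A\Omega_{\CO_p}$ is zero. This is Lemma \ref{lem:local} if $p\in X$, and if $p\notin X$ the whole module is zero. By \eqref{eq:inj}, the annihilator $\fa\subset A$ of $\kappa$ is not contained in $\fm_p$.

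Thus a finite set of generators of $\fa$ has no common zero in $K\setminus\{0\}$. The analytic Nullstellensatz gives $\fm^k\subset\fa\,\CO$ for some $k\geq1$. So $\fm^k$ kills the image of $\kappa$ in $T\otimes_A\Omega_\CO$, and this is \eqref{eq:relation}.
\end{proof}

\section{Construction of an algebraic model}\label{sec:model}
The idea of joining an analytic germ to an algebraic one by truncating the parameters of an algebraic family is due to Mostowski \cite{Mos}, and was developed in \cite{BPR}. In those papers the resulting deformation is topologically trivial. See also \cite{GM} for an analytic equivalence in the case of meromorphic functions of two variables. We show that the deformation is holomorphically trivial, provided that it carries the identities \eqref{eq:relation} along.

\begin{prop}\label{prop:model}
In the situation of Proposition \ref{prop:relation}, with $0\in X$, the germ $(X,0)$ is algebraic.
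\end{prop}

We first construct the deformation. The derivation $g\mapsto\sum_j\partial_jg\,\dd x_j$ defines an $\CO$-linear map $\Pi:\Omega_\CO\to\Omega_\CO$ with $\Pi^2=\Pi$. Its image is the free module on the $\dd x_j$, which we identify with the module of holomorphic one forms. Apply $1-\Pi$ to \eqref{eq:relation}, and put $\eta_\mu=(1-\Pi)\zeta_\mu$ and $\theta'_\mu=(1-\Pi)\theta_\mu$. Since $\Pi\,\dd f=J\,\dd x$, we obtain
\begin{equation}\label{eq:normalized}
\mu\,\dd f=J(\mu\,\dd x+\eta_\mu)+\theta'_\mu f,\qquad \Pi\,\eta_\mu=0 .
\end{equation}

The homomorphism $\CC[x]\to\CO$ is regular, by the argument used for $A$ above. By Popescu's theorem, $\CO$ is a filtered colimit of smooth $\CC[x]$-algebras, and $\Omega_\CO$ is the colimit of their modules of differentials. The first equations in \eqref{eq:normalized} involve finitely many elements. Hence there are a smooth $\CC[x]$-algebra $B$, a $\CC[x]$-homomorphism $\rho:B\to\CO$, and lifts $F$, $G$, $\WT\eta_\mu$, $\WT\theta_\mu$ of $f$, $J$, $\eta_\mu$, $\theta'_\mu$, such that
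\begin{equation}\label{eq:lifted}
\mu\,dF=G(\mu\,dx+\WT\eta_\mu)+\WT\theta_\mu F
\end{equation}
for all monomials $\mu$ of degree $k$. These are identities of ordinary algebraic one forms on the smooth scheme $W=\Spec B$.

The homomorphism $\rho$ is a germ of a holomorphic section $\sigma:(\CC^N,0)\to(W,b)$ of the projection $W\to\CC^N$, and we have
$$F\circ\sigma=f,\qquad \sigma^*\WT\eta_\mu=\Pi\,\eta_\mu=0 .$$
Choose $z_1,\dots,z_s\in B$, vanishing at $b$, such that $(x,z)$ are local holomorphic coordinates on $W$ at $b$. Then $\sigma(x)=(x,u(x))$ with $u(0)=0$. Let $u'$ be the Taylor polynomial of $u$ of degree $2k$. For $t\in\CC$, put
$$u_t=u+t(u'-u),\qquad f_t(x)=F(x,u_t(x)),\qquad G_t(x)=G(x,u_t(x)).$$
Since $u_t(0)=0$, these are holomorphic in $(x,t)$ near $\{0\}\times\CC$. Let $(X_t,0)$ be the germ of the complex subspace defined by the entries of $f_t$. Then $X_0=X$.

Fix $t_0\in\CC$. Let $R=\CC\{x,t-t_0\}$ and $\fn=(x_1,\dots,x_N)R$, and let $\mathcal I\subset R$ be the ideal generated by the entries of $f_t$.

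\begin{lemma}\label{lem:field}
There are $v_1,\dots,v_N\in\fn$ such that the vector field $\partial_t+\sum_jv_j\partial_j$ preserves $\mathcal I$.
\end{lemma}
\begin{proof}
We work in the $R$-module $(R/\mathcal I)^r$. Let $M$ be the submodule generated by the columns of $G_t$, and let $M'$ be the submodule generated by $\partial_1f_t,\dots,\partial_Nf_t$. For $t\neq0$ the matrix $G_t$ need not be the Jacobian matrix of $f_t$, so we have to compare these two submodules.

First, evaluate \eqref{eq:lifted} on $\partial/\partial z_a$ and substitute $z=u_t(x)$. This shows that
$$\fn^k\cdot\frac{\partial F}{\partial z_a}(x,u_t(x))\subset M .$$
As the entries of $u'-u$ lie in $\fn^{2k+1}$, we get
\begin{equation}\label{eq:first}
\partial_tf_t=\sum_a(u'_a-u_a)\frac{\partial F}{\partial z_a}(x,u_t(x))\in\fn^{k+1}M .
\end{equation}

Next, pull back \eqref{eq:lifted} by $(x,t)\mapsto(x,u_t(x))$ and evaluate on $\partial/\partial x_j$. With $e_j$ the $j$-th standard basis vector, we find
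$$\mu\,\partial_jf_t=\mu\,G_te_j+G_t\,\epsilon_{\mu j}\qquad\textrm{in }(R/\mathcal I)^r,$$
where $\epsilon_{\mu j}\in R^N$ is the coefficient of $dx_j$ in the pull-back of $\WT\eta_\mu$. Both $u_t-u$ and $\partial_j(u_t-u)$ have entries in $\fn^{2k}$. So $\epsilon_{\mu j}$ is congruent modulo $\fn^{2k}$ to the coefficient of $dx_j$ in $\sigma^*\WT\eta_\mu$, which is zero. Hence
$$\fn^kM\subset\fn^kM'+\fn^{2k}M .$$
Since $k\geq1$, Nakayama's lemma applies to the finitely generated module $(\fn^kM+\fn^kM')/\fn^kM'$, and gives $\fn^kM\subset\fn^kM'$.

Together with \eqref{eq:first}, this shows that $\partial_tf_t\in\fn^{k+1}M'$. So there are $v_j\in\fn$ with $\partial_tf_t+\sum_jv_j\partial_jf_t=0$ in $(R/\mathcal I)^r$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
The flow of the vector field in Lemma \ref{lem:field} translates $t$, and it preserves both $\mathcal I$ and the line $\{0\}\times\CC$. So $(X_t,0)\cong(X_{t_0},0)$ for all $t$ near $t_0$. As $t_0$ was arbitrary and $\CC$ is connected, we have $(X,0)\cong(X_1,0)$. Finally, $(X_1,0)$ is isomorphic to the germ at $b$ of the closed subscheme of $W$ defined by the algebraic equations $F=0$ and $z=u'(x)$.
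\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
By Proposition \ref{prop:reduce}, it is enough to show that $(X,x)$ is algebraic. We use induction on its dimension, the case of dimension zero being trivial. By Lemma \ref{lem:discrete}, we may shrink $X$ so that $\Sigma\subset\{x\}$. For $p\neq x$, Lemma \ref{lem:split} gives $(X,p)\cong(X',p)\times(\CC^2,0)$, where $X'$ has symplectic singularities. By the induction hypothesis $(X',p)$ is algebraic, and hence so is $(X,p)$. Proposition \ref{prop:model} now shows that $(X,x)$ is algebraic.
\end{proof}

\begin{remark}\label{rmk:whitney}
Algebraicity does not follow from rationality alone. Let $\gamma=4e^t$, and consider Whitney's family of five lines
$$w=xy(y-x)\big(y-(3+t)x\big)\big(y-\gamma x\big).$$
The hypersurface $uv=w$ in $(\CC^5,0)$ is a deformation of a Du Val singularity of type $A_4$, so it is rational and Gorenstein. It is not algebraic. Indeed, let $k$ be the fraction field of $\CC\{t\}$. Choose a $\CC$-derivation $\delta$ of $k$ with $\delta t=0$ and $\delta\gamma=1$, and let it act on the coefficients of $k[[x,y,u,v]]$. If \eqref{eq:star} held, then applying $\delta$ and setting $u=v=0$ would give
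$$\delta w\in(w,\partial_xw,\partial_yw,\partial_tw)\,k[[x,y]].$$
Comparing terms of degree five, we would find $a\in k$ such that $(\delta-a\partial_t)w$ is tangent to the $GL_2$-orbit of $w$. Then $\delta-a\partial_t$ would kill both cross ratios $3+t$ and $\gamma$, which is impossible.

Rationality cannot be dropped from Theorem \ref{thm} either. The regular locus of the log canonical surface $x^4+y^4+z^4+xyz=0$ has a symplectic form, but the singularity at the origin is not quasi-homogeneous.
\end{remark}

\section{Resolutions and contact singularities}\label{sec:app}
\subsection{Classification and metrics}
Local theorems about algebraic symplectic singularities now apply to analytic ones. We record two examples.
\begin{cor}
\begin{enumerate}
\item Up to holomorphic symplectomorphism, there are only countably many germs of complex analytic symplectic singularities.
\item If $(X,\omega)$ has symplectic singularities, then every point has a neighbourhood $U$ such that $U_\reg$ carries a hyperk\"ahler metric with holomorphic symplectic form $\omega$.
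\end{enumerate}
\end{cor}
\begin{proof}
For (1), combine Theorem \ref{thm} with Namikawa's theorem \cite{Na2}, by which there are only finitely many conical symplectic varieties with given dimension and given maximal degree of generators. For (2), the germ is algebraic by Theorem \ref{thm}. By \cite{Od}, it is then isomorphic to the germ of a cone whose regular locus is hyperk\"ahler. Theorem \ref{darboux} identifies the holomorphic symplectic form of that metric with $\omega$.
\end{proof}

\subsection{Neighbourhoods of exceptional fibres}
A \emph{conical symplectic resolution} is a $\CC^*$-equivariant projective resolution $\WT C\to C$ of a conical symplectic variety, such that $\omega_C$ extends to a symplectic form on $\WT C$.

\begin{theorem}\label{thm:res}
Let $Y$ be a holomorphic symplectic manifold, let $\pi:Y\to X$ be a projective bimeromorphic map onto a normal complex space, and let $x\in X$. Then, over a neighbourhood of $x$, the map $\pi$ is symplectomorphic to the restriction of a conical symplectic resolution over a neighbourhood of the vertex.
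\end{theorem}
\begin{proof}
The map $\pi$ is an isomorphism outside a subset of $X$ of codimension at least two. So the form on $Y$ induces a symplectic form on $X_\reg$, and $X$ has symplectic singularities. By Theorem \ref{thm}, we may assume that $X$ is a connected $S^1$-invariant Stein neighbourhood of the vertex in a conical symplectic variety $C$. We may also assume that $Y$ has a $\pi$-very ample line bundle $L$.

Let $\xi$ be the Euler field of $C$. The form $i_\xi\omega_C$ extends to $Y$ by Theorem \ref{thm:pull}. As $Y$ is symplectic, $\xi$ lifts to $Y$, and as $\pi$ is proper, so does the $S^1$-action. Since $H^1(Y,\CO_Y)=0$, the field $\xi$ lifts further to a fibrewise linear vector field on $L$. One full turn of the resulting flow multiplies $L$ by a nowhere vanishing $S^1$-invariant holomorphic function. This function descends to $X$, and it is constant because the weights on $C$ are positive. After adding a constant to the lift, we obtain an $S^1$-action on $L$.

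Since $X$ is Stein, $L^{-1}$ has a non-zero section. Taking a Fourier component, we find a non-zero section $s$ which is an eigenvector of $S^1$. Then $\mathcal J=s\cdot\pi_*L\subset\CO_X$ is an invariant coherent ideal, and $Y$ is the blow-up of $\mathcal J$ because $L$ is $\pi$-very ample. The stalk $\mathcal J_0$ contains the homogeneous components of its elements. By Krull's intersection theorem, it is therefore generated by homogeneous regular functions on $C$.

Let $\WT C\to C$ be the blow-up of the ideal generated by these functions. It is equivariant, and it agrees with $\pi$ over a neighbourhood of the vertex. The $\CC^*$-action moves every point of $\WT C$ into the preimage of this neighbourhood. Hence $\WT C$ is smooth and symplectic.
\end{proof}

\subsection{Contact singularities}
Contact singularities were introduced by Campana and Flenner \cite{CF}, who showed that they are never isolated. We obtain a normal form for them.

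\begin{theorem}\label{thm:contact}
Let $(X,x)$ be a germ of dimension $2n+1\geq3$ with rational singularities. Let $\theta$ be a reflexive one form such that $\theta\wedge(d\theta)^n$ has no zero on $X_\reg$. Then there exist a conical symplectic variety $(C,\omega_C)$ and an isomorphism $(X,x)\cong(C,0)\times(\CC,0)$ under which
$$\theta=dz+\tfrac1l\,i_\xi\omega_C .$$
Here $z$ is the coordinate on $\CC$, $\xi$ is the Euler field of $C$, and $l$ is the weight of $\omega_C$.
\end{theorem}
\begin{proof}
Let $v$ be the Reeb field, defined by $\theta(v)=1$ and $i_vd\theta=0$. Lemma \ref{lem:contract} with $Z=\{x\}$ shows that $v(x)\neq0$. By \eqref{flowbox}, we have $(X,x)\cong(X',x)\times(\CC,0)$ with $v=\partial/\partial z$. The form $\theta-dz$ is invariant under $v$ and vanishes on $v$. So it is the pull-back of a reflexive form $\alpha$ on $X'$, and $d\alpha$ is symplectic.

By Theorem \ref{thm}, we may identify $(X',d\alpha)$ with the germ of some $(C,\omega_C)$ at its vertex. The form $\alpha-\frac1l i_\xi\omega_C$ is closed. By Lemma \ref{lem:poincare}, it equals $dh$ for a function $h$ with $h(0)=0$. Replacing $z$ by $z+h$ gives the normal form.
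\end{proof}

\end{document}
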